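\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\ord}{\textnormal{Ord}}
\newcommand{\powerset}{\mathcal{P}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\chang}{\mathcal{C}^{+}}
\newcommand{\res}{{\restriction}}
\newcommand{\cat}{{}^{\frown}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}

\title[All uncountable cardinals singular]{Making all uncountable cardinals singular without strong compactness}
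\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the consistency strength, over ZF, of the statement that every uncountable cardinal is singular. Gitik obtained a model of this statement from a proper class of strongly compact cardinals. We first show that a proper class of Woodin limits of Woodin cardinals is enough. The statement is therefore strictly weaker than the existence of one measurable Woodin cardinal, and so than the existence of one superstrong cardinal. We then show that our model has the same reals as the ground model, that it collapses no cardinals, and that all of its sets of reals are Lebesgue measurable and have the Baire property. A few questions are listed at the end.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The regularity of successor cardinals is one of the first consequences of the Axiom of Choice, and one of the first that forcing showed to be unprovable without it. In the model of Feferman and L\'evy \cite{feferman-levy}, $\omega_1$ is singular. The strongest result in this direction is a theorem of Gitik \cite{gitik-singular} from 1980. If a proper class of strongly compact cardinals is consistent with ZFC, then it is consistent with ZF that \emph{every} uncountable cardinal has cofinality $\omega$.

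In this paper, we address the problem of whether cardinals of this magnitude are needed for Gitik's theorem. Some large cardinals certainly are. Schindler \cite{schindler} connected successive singular cardinals with inner models for Woodin cardinals. Busche and Schindler \cite{busche-schindler} then proved that if all uncountable cardinals are singular, the Axiom of Determinacy AD holds in the $L(\mathbb{R})$ of a generic extension of HOD. In the other direction, Apter \cite{apter-ad} forced over a model of AD to make all uncountable cardinals below $\Theta$ singular. His construction says nothing about the cardinals above $\Theta$, and we know of no published upper bound for the full statement that lies below a strongly compact cardinal.

We will show that a proper class of Woodin limits of Woodin cardinals suffices. This hypothesis holds in $V_\delta$ whenever $\delta$ is a measurable Woodin cardinal. So the singularity of all uncountable cardinals does not reach a superstrong cardinal in consistency strength, let alone a supercompact one. A comparable drop was recently found by Blue, Larson and Sargsyan \cite{bls} for the failure of $\square_\kappa$ at all uncountable $\kappa$, using different methods. We do not determine the exact strength. Nor do we prove that Gitik's hypothesis implies the consistency of ours, which is a question about lower bounds for strong compactness.

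Let us describe the idea. Gitik adds a cofinal $\omega$-sequence to every regular cardinal. To keep the Power Set Axiom, he guides these sequences by ultrafilters whose completeness tends to infinity, and it is strong compactness that provides them. We use club filters instead, whose completeness comes for free in ZFC. They are not ultrafilters in $V$, but by a theorem of Woodin they measure all sets in a suitable version of the Chang model. Like Apter, we will therefore force over a choiceless model that has many measures. The conditions are trees with finite support, in the style of Gitik's forcing and of the extender-based Prikry forcing of Gitik and Magidor \cite{gitik-magidor}.

There is one obstacle. The Chang model may have arbitrarily large regular cardinals $\lambda$ whose cofinality in $V$ is small. These have to be singularised too, but $V$ guarantees little completeness for their filters. Moreover, we cannot assume that the Chang model knows which cardinals these are. We deal with this by defining the forcing without reference to cofinalities, and then choosing the generic object over $V$ rather than over the Chang model. The sequence added at $\lambda$ is then eventually the image, under a function in $V$, of the sequence added at $\cf(\lambda)$. This allows us to count the subsets of a given set from the outside.

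The paper is arranged in the following way. Section \ref{sec:prelim} fixes notation, states Woodin's theorem, and introduces the filters. The results then fall into two groups. Section \ref{sec:cof} is about cofinalities, and contains the construction of the model and the consistency result. Section \ref{sec:reals} is about what the construction preserves. We show there that no reals are added and no cardinals are collapsed, and that the sets of reals of the model have the classical regularity properties. Section \ref{sec:ques} collects the questions that we leave open.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{jech} for forcing and stationary sets, and to \cite{kanamori} for large cardinals and determinacy. Stronger conditions are smaller. The ground model $V$ satisfies ZFC, and cofinalities, cardinalities and clubs are computed in $V$ unless we say otherwise. In a model of ZF, a \emph{cardinal} is an initial ordinal. If $N$ is an inner model, we write $N_\gamma$ for $V_\gamma\cap N$, computed in the universe in which $N$ is defined.

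We need two standard facts about clubs in $\powerset_{\omega_1}X$ (see \cite[Chapter 8]{jech}). By a theorem of Kueker, every club contains all countable sets closed under some function $f:X^{<\omega}\to X$. By a theorem of Menas, if $X\subseteq Y$, then $A\subseteq\powerset_{\omega_1}X$ contains a club iff $\{y\in\powerset_{\omega_1}Y\mid y\cap X\in A\}$ does.

Let $F$ be the class of pairs $\langle\lambda,A\rangle$ such that $\lambda$ is an ordinal and $A\subseteq\powerset_{\omega_1}({}^\omega\lambda)$ contains a club. The \emph{Chang model with club filters} is
$$\chang=L({}^\omega\ord)[F].$$
It is an inner model of ZF which contains every $\omega$-sequence of ordinals, and $F\cap x\in\chang$ for every $x\in\chang$. Large cardinals enter our arguments only through the following theorem, and through the existence of one inaccessible cardinal. Accounts of the theorem can be found in the introductions of \cite{ikegami-trang} and \cite{gms}.

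\begin{thm}{\bf (Woodin \cite{woodin})}\label{thm:woodin}
Suppose there is a proper class of Woodin cardinals which are limits of Woodin cardinals.
\begin{enumerate}
\item For every ordinal $\lambda$, every subset of $\powerset_{\omega_1}({}^\omega\lambda)$ that belongs to $\chang$ either contains a club or is disjoint from a club.
\item $\chang$ satisfies {\rm AD}.
\end{enumerate}
\end{thm}

The forcing will be guided by projections of the club filter to finite tuples of ordinals.

\begin{defn}\label{defn:filters}
Suppose $\rho$ is inaccessible. Let $\Lambda=\{\lambda<\rho\mid\cf(\lambda)>\omega\}$. For a finite $a\subseteq\Lambda$, let $K_a=\prod_{\lambda\in a}\lambda$. For a countable $x\subseteq\rho$, define $\chi_a(x)\in K_a$ by $\chi_a(x)(\lambda)=\sup(x\cap\lambda)$. We let $\F_a$ consist of the sets $A\subseteq K_a$ such that $\chi_a(x)\in A$ for club many $x\in\powerset_{\omega_1}\rho$.
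\end{defn}

\begin{prop}\label{prop:filters}
Let $a\subseteq b$ be finite subsets of $\Lambda$.
\begin{enumerate}
\item $\F_a$ is a proper, countably complete filter. If $\lambda\in a$ and $\xi<\lambda$, then $\{u\in K_a\mid u(\lambda)>\xi\}\in\F_a$.
\item $A\in\F_a$ iff $\{u\in K_b\mid u\res a\in A\}\in\F_b$. In particular, if $B\in\F_b$, then $\{u\res a\mid u\in B\}\in\F_a$.
\item If $\lambda$ and $\nu=\cf(\lambda)$ both lie in $a$, and $e:\nu\to\lambda$ is increasing, continuous and cofinal, then $\{u\in K_a\mid u(\lambda)=e(u(\nu))\}\in\F_a$.
\item If $\kappa<\rho$ is an infinite cardinal and $\cf(\lambda)>\kappa$ for all $\lambda\in a$, then $\F_a$ is $\kappa^+$-complete.
\end{enumerate}
\end{prop}

\begin{proof}
Clauses (1) and (2) are immediate from the definition. Fix a regular $\theta>2^\rho$. For (3), if $X\prec H_\theta$ is countable and $e\in X$, then $e[X\cap\nu]$ is cofinal in $X\cap\lambda$. By continuity, $\sup(X\cap\lambda)=e(\sup(X\cap\nu))$.

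For (4), let $A_\xi\in\F_a$ for $\xi<\kappa$. Choose $f_\xi:\rho^{<\omega}\to\rho$ so that $\chi_a(x)\in A_\xi$ whenever $x$ is countable and closed under $f_\xi$. Let $X\prec H_\theta$ be countable and contain $a$ and $\langle f_\xi\mid\xi<\kappa\rangle$. Given $\xi<\kappa$, put
$$X[\xi]=\{g(\xi)\mid g\in X\text{ is a function with domain }\kappa\}.$$
This is a countable elementary submodel of $H_\theta$ which includes $X\cup\{\xi\}$, so $X[\xi]\cap\rho$ is closed under $f_\xi$. For $\lambda\in a$ and $g\in X$ with domain $\kappa$, the ordinal $\sup(\ran(g)\cap\lambda)$ is less than $\lambda$ and belongs to $X$. Hence $\sup(X[\xi]\cap\lambda)=\sup(X\cap\lambda)$, and so $\chi_a(X\cap\rho)=\chi_a(X[\xi]\cap\rho)\in A_\xi$. Thus $\chi_a(X\cap\rho)\in\bigcap_{\xi<\kappa}A_\xi$ for every such $X$.
\end{proof}

We isolate the properties of $\chang$ that the construction uses.

\begin{defn}\label{defn:suitable}
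Suppose $\rho$ is inaccessible. An inner model $C$ of ZF is \emph{suitable for $\rho$} if the following hold.
\begin{enumerate}
\item ${}^\omega\rho\subseteq C$.
\item For every finite $a\subseteq\Lambda$ and every $A\in\powerset(K_a)\cap C$, either $A$ or $K_a\setminus A$ is in $\F_a$.
\item The sequence $\langle\F_a\cap C\mid a\in[\Lambda]^{<\omega}\rangle$ belongs to $C$.
\end{enumerate}
\end{defn}

\begin{cor}\label{cor:suitable}
Under the hypothesis of Theorem \ref{thm:woodin}, $\chang$ is suitable for every inaccessible $\rho$.
\end{cor}

\begin{proof}
Clause (1) is clear, and it implies that $\Lambda\in\chang$. Identify each $\xi<\rho$ with the constant sequence with value $\xi$, so that $\rho\subseteq{}^\omega\rho$. For $A\subseteq K_a$, let $A^*=\{y\in\powerset_{\omega_1}({}^\omega\rho)\mid\chi_a(y\cap\rho)\in A\}$. By Menas' theorem, $A\in\F_a$ iff $\langle\rho,A^*\rangle\in F$. For $A\in\chang$, the set $A^*$ is computed correctly in $\chang$. So (2) follows from Theorem \ref{thm:woodin}(1), and (3) follows from the amenability of $F$ to $\chang$.
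\end{proof}

\section{Results on cofinalities}\label{sec:cof}

Our first theorem turns any suitable model into a model in which all uncountable cardinals are singular.

\begin{thm}\label{thm:main}
Suppose $\rho$ is inaccessible and $C$ is suitable for $\rho$. Then there is a $\rho$-c.c.\ partial ordering $\p$ such that for every $V$-generic $G\subseteq\p$, $V[G]$ has an inner model $N$ of {\rm ZF} with
$$N_\rho\models{\rm ZF}+\text{``every nonzero limit ordinal has cofinality }\omega\text{''}.$$
\end{thm}

\begin{proof}
For a finite $a\subseteq\Lambda$, an \emph{$a$-node} is a finite sequence $t$ of elements of $K_a$. We view $t$ as an array of ordinals $t(m,\lambda)$, for $m<|t|$ and $\lambda\in a$. We write $t\res m$ for the initial segment of length $m$. For $a'\subseteq a$, we write $t|a'$ for the $a'$-node obtained by deleting the coordinates outside $a'$, and if $T$ is a set of $a$-nodes, then $T|a'=\{t|a'\mid t\in T\}$.

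A condition in $\p$ is a set $T$ of $a$-nodes, for some non-empty finite $a=\dom(T)\subseteq\Lambda$, such that:
\begin{enumerate}
\item $T$ is closed under initial segments.
\item There is $s\in T$, the \emph{stem} of $T$, which is comparable with every node of $T$.
\item For every $t\in T$ extending $s$, $\{u\in K_a\mid t\cat u\in T\}\in\F_a$.
\end{enumerate}
The stem is unique, since the members of $\F_a$ are infinite. We put $S\le T$ iff $\dom(T)\subseteq\dom(S)$ and $S|\dom(T)\subseteq T$.

If $t\in T$ extends the stem, then the set $T_t$ of nodes of $T$ comparable with $t$ is a condition below $T$. If $\emptyset\ne a'\subseteq\dom(T)$, then by Proposition \ref{prop:filters}(2), $T|a'$ is a condition above $T$ with stem $s|a'$. It follows that if $S\le T$, then the stem of $S$, restricted to $\dom(T)$, extends the stem of $T$. The domain of $T$ can be enlarged to any finite $b\supseteq\dom(T)$: choose a $b$-node $s'$ with $s'|\dom(T)=s$, and take all $b$-nodes $t$ comparable with $s'$ such that $t|\dom(T)\in T$.

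Let $\q=\p\cap C$. By Definition \ref{defn:suitable}(3), $\q\in C$. All of the operations just described preserve membership in $\q$.

\begin{claim}\label{claim:compatible}
Conditions $T_0,T_1\in\p$ are compatible iff there is a $(\dom(T_0)\cup\dom(T_1))$-node $t$ such that for each $i<2$, $t|\dom(T_i)$ lies in $T_i$ and extends its stem. Two conditions in $\q$ which are compatible in $\p$ are compatible in $\q$. Moreover, $\p$ is $\rho$-c.c.
\end{claim}

\begin{proof}
The stem of a common extension, suitably restricted, is such a node. Conversely, given $t$, consider the nodes $t'$ comparable with $t$ such that $t'|\dom(T_i)\in T_i$ for both $i$. By Proposition \ref{prop:filters}(2) they form a common extension, and it lies in $C$ if $T_0$ and $T_1$ do.

In particular, two conditions are compatible if their stems have the same length and agree on the common domain. Among any $\rho$ conditions, we can find $\rho$ many whose domains form a $\Delta$-system, and whose stems have the same length and the same restriction to the root. These are pairwise compatible.
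\end{proof}

Suppose $Y\in C$ is a set of $a$-nodes. Say that $Y$ is \emph{$0$-large at $t$} if $t\in Y$, and that $Y$ is \emph{$(k+1)$-large at $t$} if
$$\{u\in K_a\mid Y\text{ is }k\text{-large at }t\cat u\}\in\F_a.$$
This recursion can be carried out in $C$, so each of the displayed sets is measured by $\F_a$. Hence for all $t$ and $k$,
\begin{equation}\label{eq:large}
\{u\in K_a\mid Y\text{ is }k\text{-large at }t\cat u\iff Y\text{ is }(k+1)\text{-large at }t\}\in\F_a.
\end{equation}
The next two claims adapt the usual proof of the strong Prikry property (compare \cite{gitik-handbook}).

\begin{claim}\label{claim:homogeneous}
Let $a\ne\emptyset$, let $s$ be an $a$-node, let $n\ge|s|$, and let $Y\in C$ be a set of $a$-nodes. There is $T\in\q$ with domain $a$ and stem $s$ whose nodes of length $n$ are either all in $Y$ or all outside $Y$.
\end{claim}

\begin{proof}
Let $T$ consist of the nodes $t$ comparable with $s$ such that whenever $|s|\le m\le\min(|t|,n)$, $Y$ is $(n-m)$-large at $t\res m$ iff $Y$ is $(n-|s|)$-large at $s$. By \eqref{eq:large}, $T$ is a condition. Taking $m=n$ shows that it is as required.
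\end{proof}

Let $G\subseteq\p$ be $V$-generic.

\begin{claim}\label{claim:generic}
$H=G\cap C$ is a $C$-generic filter on $\q$.
\end{claim}

\begin{proof}
$H$ is upward closed in $\q$, and by Claim \ref{claim:compatible} its members are pairwise compatible in $\q$. So it is enough to show that every dense open $D\subseteq\q$ in $C$ is predense in $\p$. Let $T\in\p$ have domain $a$ and stem $s$, and let
$$Y=\{s'|a\mid s'\text{ is the stem of some }S\in D\text{ with }a\subseteq\dom(S)\}.$$
Let $B$ be the set of $a$-nodes $t$ such that for no $k$ is $Y$ $k$-large at $t$. Both sets are in $C$, and they are disjoint. By \eqref{eq:large} and countable completeness, if $t\in B$, then $\{u\mid t\cat u\in B\}\in\F_a$.

Suppose that $s\in B$. Then the nodes $t$ comparable with $s$ such that $t\res m\in B$ whenever $|s|\le m\le|t|$ form a condition in $\q$. Extend it to some $S\in D$, with stem $s'$. Then $s'|a\in B\cap Y$, which is impossible.

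So $Y$ is $k$-large at $s$ for some $k$. As $\F_a$ is a proper filter, we can extend $s$ within $T$, in $k$ steps, to a node $t\in T\cap Y$. Choose $S\in D$ whose stem $s'$ satisfies $s'|a=t$. By Claim \ref{claim:compatible}, $S$ is compatible with $T$.
\end{proof}

For $\lambda\in\Lambda$ and $m<\omega$, let $c_\lambda(m)=s(m,\lambda)$, where $s$ is the stem of any condition in $G$ for which this entry is defined. By Claim \ref{claim:generic}, $H$ determines the same sequences. By Proposition \ref{prop:filters}(1) and density, $c_\lambda$ is cofinal in $\lambda$. For a finite $a\subseteq\Lambda$, let $c^a\res n$ be the $a$-node of length $n$ with entries $c_\lambda(m)$. If $T\in G$ has domain $a$, then $c^a\res n\in T$ for every $n$.

We can now define the model. Let
$$Z=({}^\omega\rho)^V\cup\bigcup_{\lambda\in\Lambda}\{z\in{}^\omega\lambda\mid z(m)=c_\lambda(m)\text{ for all but finitely many }m\},$$
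and let $N=L(Z)$. Since $Z\in C[H]$, $N$ is an inner model of ZF inside $C[H]$. Every nonzero limit ordinal below $\rho$ has a cofinal $\omega$-sequence in $Z$, and this sequence has rank less than $\rho$. What has to be shown is that $N_\rho$ satisfies ZF.

Every element of $L(Z)$ is constructed from finitely many ordinals and members of $Z$. So there is a surjection $\Phi:\ord\times Z^{<\omega}\to N$ which is defined in $L(Z)$ from $Z$ by a fixed formula. We may arrange that $\Phi(\alpha,\emptyset)=\alpha$ and $\Phi(0,\langle z\rangle)=z$.

A \emph{code} is either a member of $({}^\omega\rho)^V$, which denotes itself, or a pair $\langle\lambda,r\rangle$ with $\lambda\in\Lambda$ and $r\in{}^{<\omega}\lambda$, which denotes $c_\lambda$ with its first $|r|$ values replaced by $r$. A \emph{term} is a pair $\tau$ consisting of an ordinal and a finite sequence of codes. Its \emph{value} $\tau^G$ is obtained by applying $\Phi$ to the ordinal and the sequences denoted. Its \emph{support} $\supp(\tau)$ is the finite set of those $\lambda$ for which some code $\langle\lambda,r\rangle$ occurs in $\tau$. Terms belong to $C$, and every element of $N$ is the value of a term.

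For terms $\sigma$ and $\tau$, let $\varphi_{\sigma,\tau}$ be the sentence of the forcing language for $\q$ over $C$ which says that the value of $\sigma$ is an element of the value of $\tau$. For a non-empty finite $a\supseteq\supp(\sigma)\cup\supp(\tau)$, let $Y(\sigma,\tau,a)$ be the set of stems of the conditions in $\q$ that have domain $a$ and force $\varphi_{\sigma,\tau}$. This set is defined in $C$, uniformly in $\sigma$, $\tau$ and $a$, and it does not depend on $G$.

\begin{claim}\label{claim:truth}
If $\sigma^G\in\tau^G$, then $c^a\res n\in Y(\sigma,\tau,a)$ for all large $n$. If $\sigma^G\notin\tau^G$, then $c^a\res n\notin Y(\sigma,\tau,a)$ for all large $n$.
\end{claim}

\begin{proof}
Write $\varphi$ for $\varphi_{\sigma,\tau}$. Choose $S\in H$ which decides $\varphi$ and has $a\subseteq\dom(S)$. We first show that $S|a$ decides $\varphi$ in the same way. If not, some $S'\le S|a$ in $\q$ decides it in the opposite way. Let $s'$ be the stem of $S'$. As $s'|a\in S|a$, there is $t\in S$ with $t|a=s'|a$, and $t$ extends the stem of $S$.

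For each $m<|t|$ and each $\lambda\in(\dom(S)\cap\dom(S'))\setminus a$, consider the permutation of $\lambda$ which exchanges $t(m,\lambda)$ and $s'(m,\lambda)$. Let $\pi$ act on all nodes by applying this permutation to the $(m,\lambda)$ entry, whenever that entry exists. Then $\pi$ commutes with restrictions and initial segments. By Proposition \ref{prop:filters}(1), it carries conditions to conditions. So $\pi$ induces an automorphism of $\q$ which lies in $C$.

Applying $\pi$ to a generic filter changes only finitely many values of the generic sequences, and none at a coordinate in $a$. It therefore changes neither $Z$ nor the values of $\sigma$ and $\tau$. Hence $\pi(S_t)$ decides $\varphi$ as $S$ does. But the stems of $\pi(S_t)$ and $S'$ have the same length and agree on the common domain. These conditions are thus compatible in $\q$, a contradiction.

Since $S|a\in G$, for all large $n$ the tree $(S|a)_{c^a\res n}$ is a condition in $\q$ with stem $c^a\res n$. It decides $\varphi$ in agreement with the truth in $C[H]$. As conditions with the same domain and stem are compatible, the claim follows.
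\end{proof}

We come to the main point, which is the only step where we compare the sequences added at ordinals of the same cofinality. Let $\kappa<\rho$ be an infinite cardinal, and let $\T\in V$ be a non-empty set of at most $\kappa$ terms whose supports are contained in $\kappa$. A \emph{table} for $\kappa$ and $\T$ is a pair $\langle d,w\rangle\in V$, where $d\subseteq\Lambda\cap(\kappa+1)$ is finite and $w$ is a set of pairs $\langle\sigma,r\rangle$ with $\sigma\in\T$ and $r$ a $(d\cup\supp(\sigma))$-node. There are at most $\kappa$ such pairs, and so at most $2^\kappa$ tables.

\begin{claim}\label{claim:table}
For every term $\tau$, there is a table $\langle d,w\rangle$ such that for all $\sigma\in\T$,
$$\sigma^G\in\tau^G\iff\langle\sigma,c^{d\cup\supp(\sigma)}\res n\rangle\in w\text{ for all large }n.$$
\end{claim}

\begin{proof}
We work in $V$. Given $T\in\p$, we find $T'\le T$ and a table which has the required property whenever $T'\in G$. By extending $T$, we may assume that $b=\dom(T)$ includes $\supp(\tau)\cup\{\kappa^+\}$, and that $\cf(\lambda)\in b$ for all $\lambda\in b$. Let $s$ be the stem of $T$, and let $n_0=|s|$. Split $b$ into the three sets
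$$d=b\cap(\kappa+1),\qquad b_0=\{\lambda\in b\mid\cf(\lambda)\le\kappa<\lambda\},\qquad b_1=\{\lambda\in b\mid\cf(\lambda)>\kappa\}.$$
Then $b_1\ne\emptyset$, and $\cf(\lambda)\in d$ for $\lambda\in b_0$. For each $\lambda\in b_0$, fix an increasing, continuous and cofinal $e_\lambda:\cf(\lambda)\to\lambda$. For $\sigma\in\T$, let $d_\sigma=d\cup\supp(\sigma)$, and let $a_\sigma$ be the disjoint union $d_\sigma\cup b_0\cup b_1$.

Fix $\sigma\in\T$ and a $d_\sigma$-node $r$ of length $n\ge n_0$. For a $b_1$-node $t$ of length $n$, let $r*t$ be the $a_\sigma$-node which agrees with $r$ on $d_\sigma$ and with $t$ on $b_1$, and whose entries at $\lambda\in b_0$ are
$$(r*t)(m,\lambda)=\begin{cases}s(m,\lambda)&\text{if }m<n_0,\\ e_\lambda(r(m,\cf(\lambda)))&\text{if }n_0\le m<n.\end{cases}$$
The functions $e_\lambda$ need not belong to $C$. However, the part of $r*t$ outside $b_1$ is one fixed finite array of ordinals, so the set
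$$Y_{\sigma,r}=\{t\mid t\text{ is a }b_1\text{-node of length }n\text{ and }r*t\in Y(\sigma,\tau,a_\sigma)\}$$
does belong to $C$. By Claim \ref{claim:homogeneous}, choose a condition $T_{\sigma,r}$ with domain $b_1$ and stem $s|b_1$ whose nodes of length $n$ are all in $Y_{\sigma,r}$ or all outside it. Let $w$ be the set of pairs $\langle\sigma,r\rangle$ for which the first alternative holds.

There are at most $\kappa$ pairs $\langle\sigma,r\rangle$. By Proposition \ref{prop:filters}(4), the intersection $T^*$ of all the $T_{\sigma,r}$ is a condition in $\p$ with stem $s|b_1$. Let $T'$ consist of those $t\in T$ such that $t|b_1\in T^*$ and
$$t(m,\lambda)=e_\lambda(t(m,\cf(\lambda)))\qquad\text{whenever }\lambda\in b_0\text{ and }n_0\le m<|t|.$$
By Proposition \ref{prop:filters}(2) and (3), $T'$ is a condition with stem $s$, and $T'\le T$.

Suppose now that $T'\in G$. Let $\sigma\in\T$ and $n\ge n_0$, and put $r=c^{d_\sigma}\res n$ and $t=c^{b_1}\res n$. Since $c^b\res n\in T'$, we have $c^{a_\sigma}\res n=r*t$ and $t\in T_{\sigma,r}$. Therefore
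$$c^{a_\sigma}\res n\in Y(\sigma,\tau,a_\sigma)\iff t\in Y_{\sigma,r}\iff\langle\sigma,r\rangle\in w.$$
By Claim \ref{claim:truth}, $\langle d,w\rangle$ is the table we want.
\end{proof}

\begin{claim}\label{claim:small}
For every $\gamma<\rho$, $N_\gamma$ has cardinality less than $\rho$ in $V[G]$.
\end{claim}

\begin{proof}
We use induction on $\gamma$. By the chain condition, $\rho$ is regular in $V[G]$, which takes care of limit stages. Suppose that the claim holds for $\gamma$. In $V[G]$, choose a term for each element of $N_\gamma$. By the chain condition again, these terms are covered by a non-empty set of terms $\T\in V$ of size less than $\rho$. Let $\kappa<\rho$ be an infinite cardinal such that $|\T|\le\kappa$ and all supports of members of $\T$ are contained in $\kappa$.

Let $y\in N_{\gamma+1}$, say $y=\tau^G$. As $y\subseteq N_\gamma$, we have $y=\{\sigma^G\mid\sigma\in\T\text{ and }\sigma^G\in\tau^G\}$. So in $V[G]$, $y$ can be recovered from the table that Claim \ref{claim:table} gives for $\tau$. Hence in $V[G]$, $N_{\gamma+1}$ has size at most $(2^\kappa)^V<\rho$.
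\end{proof}

Since $N$ satisfies ZF and $\rho>\omega$ is a limit ordinal, $N_\rho$ satisfies every axiom of ZF, except possibly Replacement. Let $f:x\to N_\rho$ be definable over $N_\rho$, where $x\in N_\rho$. Then $f\in N$. By Claim \ref{claim:small} and the regularity of $\rho$ in $V[G]$, the ranks of the values of $f$ are bounded below $\rho$. So $\ran(f)\in N_\rho$, and Theorem \ref{thm:main} is proved.
\end{proof}

\begin{cor}\label{cor:consistency}
If there is a proper class of Woodin limits of Woodin cardinals, then the theory
$${\rm ZF}+\text{``every uncountable cardinal has cofinality }\omega\text{''}$$
is consistent. Consequently, this theory has strictly lower consistency strength than {\rm ZFC} together with one measurable Woodin cardinal, or with one superstrong cardinal.
\end{cor}

\begin{proof}
Let $\rho$ be any inaccessible cardinal. By Corollary \ref{cor:suitable} and Theorem \ref{thm:main}, the theory has a set model in a forcing extension, and its consistency is absolute to $V$.

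Suppose $\delta$ is a measurable Woodin cardinal. Being Woodin is a $\Pi^1_1$ property, so by reflection $\delta$ is a limit of Woodin cardinals. Reflecting once more, $\delta$ is a limit of Woodin limits of Woodin cardinals. Thus $V_\delta$ satisfies ZFC and the hypothesis of the corollary. Finally, every superstrong cardinal is measurable and Woodin \cite[Section 26]{kanamori}.
\end{proof}

\begin{rmrk}
By the theorem of Busche and Schindler \cite{busche-schindler} quoted in Section \ref{sec:intro}, Theorem \ref{thm:main} also gives a lower bound. The existence of an inaccessible $\rho$ and a model suitable for $\rho$ implies the consistency of ZF + AD.
\end{rmrk}

\section{Results on cardinals and sets of reals}\label{sec:reals}

Gitik's construction starts by collapsing an initial segment of the cardinals to $\omega$. We now show that the construction of Section \ref{sec:cof} collapses nothing, and that it leaves the real line unchanged. Throughout this section, $\rho$, $C$, $G$ and $N$ are as in the proof of Theorem \ref{thm:main}, and we keep the notation of that proof.

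\begin{thm}\label{thm:preservation}
$N$ has the same reals as $V$, and every cardinal of $V$ below $\rho$ is a cardinal of $N$.
\end{thm}

\begin{proof}
Let $\kappa<\rho$ be an infinite cardinal of $V$, let $\kappa\le\gamma<(\kappa^+)^V$, and let $y\in N$ be a subset of $\gamma$. The terms $\langle\alpha,\emptyset\rangle$ for $\alpha<\gamma$ have empty support, and their values are the ordinals below $\gamma$. By Claim \ref{claim:table}, $y$ is definable from a set in $V$ and the sequences $c_\lambda$ for $\lambda\in d$, where $d$ is a finite subset of $\Lambda\cap(\kappa+1)$. If $d=\emptyset$, then $y\in V$. This is always the case when $\kappa=\omega$. Since the reals of $V$ lie in $Z$, the first assertion follows.

Suppose that $d\ne\emptyset$. Let $\p_d$ be the set of conditions with domain $d$, and let $G_d=G\cap\p_d$. If $T\in G$ and $d\subseteq\dom(T)$, then $T|d\in G_d$. So $G_d$ is a filter on $\p_d$ which determines $c_\lambda$ for all $\lambda\in d$.

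To see that $G_d$ is $V$-generic, let $D\subseteq\p_d$ be dense and let $T\in\p$, where without loss of generality $d\subseteq\dom(T)$. Choose $S\in D$ below $T|d$. The stem of $S$ is $t|d$ for some $t\in T$ extending the stem of $T$. By Claim \ref{claim:compatible}, $S$ and $T$ are compatible. Thus $D$ is predense in $\p$, and $G_d$ meets it.

There are at most $\kappa$ many $d$-nodes, and conditions in $\p_d$ with the same stem are compatible. Hence $\p_d$ is $\kappa^+$-c.c. As $y\in V[G_d]$, $y$ does not code a well-ordering of type $(\kappa^+)^V$. So the successor cardinals of $V$ below $\rho$ are cardinals in $N$, and therefore so are their limits.
\end{proof}

Countable choice for reals fails in $N_\rho$, since $\omega_1$ is singular there. We therefore understand the regularity properties in the strong sense, with witnesses given by Borel codes. By Theorem \ref{thm:preservation}, $N_\rho$ and $V$ have the same Borel codes, and these define the same sets. Below, $\I$ is either the null ideal or the meagre ideal on ${}^\omega2$, as computed in $V$.

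\begin{thm}\label{thm:regularity}
Suppose in addition that every set of reals in $C$ is Lebesgue measurable and has the Baire property. Then for every $A\subseteq{}^\omega2$ in $N$, there are Borel sets $E$ and $M$ of $V$ such that $M\in\I$ and $A\mathbin{\triangle}E\subseteq M$.
\end{thm}

\begin{proof}
We first recall the following well-known consequence of the hypothesis.

\begin{claim}\label{claim:unions}
If $\langle M_\xi\mid\xi<\alpha\rangle\in C$ is a sequence of members of $\I$, then its union is in $\I$.
\end{claim}

\begin{proof}
Take a counterexample with $\alpha$ least, and let $X$ be its union. For $x\in X$, let $\xi_x$ be the least $\xi$ with $x\in M_\xi$. The relation $R=\{\langle x,y\rangle\in X^2\mid\xi_x\le\xi_y\}$ is in $C$, so it is measurable and has the Baire property. By minimality, $\{x\mid\langle x,y\rangle\in R\}\in\I$ for every $y$. By the theorem of Fubini or of Kuratowski and Ulam, $R$ is null or meagre respectively. Then so is $X^2=R\cup R^{-1}$, and hence $X\in\I$.
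\end{proof}

Let $A=\tau^G$. As in Claim \ref{claim:table}, we work in $V$ and start with an arbitrary $T\in\p$. We may assume that $a=\dom(T)$ includes $\supp(\tau)$. Let $s$ be the stem of $T$. For $x\in{}^\omega2$, the term $\sigma_x=\langle0,\langle x\rangle\rangle$ has empty support and value $x$. For each $a$-node $t$, let
$$B_t=\{x\in{}^\omega2\mid t\in Y(\sigma_x,\tau,a)\}.$$
The map $t\mapsto B_t$ belongs to $C$. By Claim \ref{claim:truth}, $x\in A$ iff $x\in B_{c^a\res n}$ for all large $n$.

The class of $B_t$ modulo $\I$ is determined by the answers to countably many questions. For category, we ask whether $B_t$ is comeagre in a given basic open set. For measure, we ask whether its intersection with a given basic open set has measure greater than a given rational. Since $C$ contains all reals, it computes the answers correctly. So for each question, the set of nodes $t$ with a positive answer lies in $C$.

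Apply Claim \ref{claim:homogeneous} to each of these sets and each $n\ge|s|$, with the stem $s$, and intersect $T$ with all of the resulting trees. By countable completeness, we obtain a condition $T'\le T$ such that for each $n\ge|s|$, the sets $B_t$ for $t\in T'$ of length $n$ are equal modulo $\I$. Choose a Borel set $E_n$ in their common class. The sequence of the $E_n$ is coded by a real, so it belongs to $C$. Hence so does the family
$$\{B_t\mathbin{\triangle}E_{|t|}\mid t\text{ is an }a\text{-node},\ |t|\ge|s|\text{ and }B_t\mathbin{\triangle}E_{|t|}\in\I\},$$
and it can be well-ordered in $C$. By Claim \ref{claim:unions}, its union is contained in a Borel set $M\in\I$. Let $E$ be the set of reals which belong to $E_n$ for all large $n$.

Suppose that $T'\in G$. For $x\notin M$ and $n\ge|s|$, we have $x\in B_{c^a\res n}$ iff $x\in E_n$. So $A\mathbin{\triangle}E\subseteq M$. Since such conditions $T'$ are dense, the theorem follows.
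\end{proof}

By Theorem \ref{thm:woodin}(2) and the classical consequences of AD \cite[Section 27]{kanamori}, the hypothesis of Theorem \ref{thm:regularity} holds for $C=\chang$. Putting everything together, we obtain the following.

\begin{cor}\label{cor:all}
Suppose there is a proper class of Woodin limits of Woodin cardinals, and $\rho$ is inaccessible. Then some set-generic extension contains a transitive model of {\rm ZF} of height $\rho$ with the following properties.
\begin{enumerate}
\item Every uncountable cardinal has cofinality $\omega$.
\item The reals are those of $V$, and every cardinal of $V$ below $\rho$ is a cardinal.
\item Every set of reals is Lebesgue measurable and has the Baire property.
\end{enumerate}
\end{cor}

\begin{rmrk}
In this model, the reals are not a countable union of countable sets. To see this, let $\langle A_n\mid n<\omega\rangle$ be a sequence of countable subsets of ${}^\omega2$ in the model. Each $A_n$ is enumerated by a real, so it is a countable set of $V$. Apply Theorem \ref{thm:regularity}, for the null ideal, to $A=\{0^n1\cat x\mid n<\omega\text{ and }x\in A_n\}$. In $V$, the set $E\setminus M$ meets each cone above $0^n1$ in a countable set, so $E\cup M$ is null. There is thus a real $x$ such that $0^n1\cat x\notin E\cup M$ for all $n$, and $x$ belongs to no $A_n$.
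\end{rmrk}

\section{Questions}\label{sec:ques}

Corollary \ref{cor:consistency} and the result of Busche and Schindler place the statement that all uncountable cardinals are singular between infinitely many Woodin cardinals and a proper class of Woodin limits of Woodin cardinals.

\begin{qst}
What is the exact consistency strength of {\rm ZF} + ``all uncountable cardinals are singular''?
\end{qst}

Theorem \ref{thm:main} uses the club filters only through their projections to finite tuples of ordinals, so its hypothesis may be much weaker than that of Theorem \ref{thm:woodin}.

\begin{qst}
What is the consistency strength of the existence of an inaccessible $\rho$ together with a model suitable for $\rho$?
\end{qst}

Finally, our forcing singularises ordinals, and it makes no attempt to decompose sets that cannot be well-ordered.

\begin{qst}
From the hypothesis of Corollary \ref{cor:consistency}, can one obtain a model of {\rm ZF} in which every set is generated from countable sets by iterating countable unions?
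\end{qst}

\end{document}
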